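# Artin's Conjecture for Diagonal Forms over All p-Adic Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a diagonal form of degree $d$ in more than $d^2$ variables has a nontrivial zero over every finite extension of $\mathbb Q_p$. There is no restriction on the prime, the degree or the ramification. The proof regards the set of approximate zeros as a polynomial condition on digits and follows its degree as the precision varies.

## 1. Introduction

Artin conjectured that a form of degree $d$ in more than $d^2$ variables over a $p$-adic field has a nontrivial zero. Terjanian [15] disproved this, but the question has remained open for diagonal forms
$$F=a_1x_1^d+\cdots+a_sx_s^d .$$
For a finite extension $K$ of $\mathbb Q_p$, let $\Gamma^*(d,K)$ be the least $s$ such that every such form over $K$ has a nontrivial zero. Artin's additive form conjecture (see [6, 7]) states that $\Gamma^*(d,K)\le d^2+1$. Davenport and Lewis [5] proved it for $K=\mathbb Q_p$ in 1963.

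The conjecture is also known for unramified extensions when $p$ is odd [11], for quadratic extensions of $\mathbb Q_2$ when $d$ is not a power of $2$ [12], for totally ramified extensions of $\mathbb Q_2$ when $d\equiv2\pmod 4$ [6], and for quartic forms over four ramified quadratic extensions of $\mathbb Q_2$ [7]. Bounds independent of $K$ go back to Birch [2]; see also [3]. The best ones we know of are due to Skinner [14]: $3d^2+1$ for odd $p$, and $8d^2+1$ for $p=2$.

**Main Results.** We prove the conjecture in full.

**Theorem 1.1.** *For every prime $p$, every finite extension $K/\mathbb Q_p$ and every $d\ge1$, we have $\Gamma^*(d,K)\le d^2+1$.*

The bound is attained when $d=p-1$ and $K$ has residue field $\mathbb F_p$ [5, 6]. Theorems 3.2 and 3.4 give smaller bounds in many degrees.

Our tools belong to the Chevalley–Warning method. Measuring degrees over the prime field is due to Moreno and Moreno [13], and degree bounds for carries are standard in Witt vector versions of the method (see [4]). We also use the contractions of [5], and maximal monomials as in [1, 10]. The new step is to compare the degrees of the indicator functions at consecutive precisions and to sum the differences over one period.

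**Organization of the paper.** Section 2 gives two general lemmas. Section 3 proves Theorem 1.1 unless $p=2$ and $d\ge4$ is a power of $2$. Section 4 refines the argument for those degrees. The appendix treats the remaining cases in degrees $4$ and $8$.

**Notation.** Let $\mathcal O$ be the ring of integers of $K$, $\pi$ a uniformizer and $v$ the valuation with $v(\pi)=1$. Put $e=v(p)$. The residue field $k$ has $q=p^f$ elements, and $[\,\cdot\,]:k\to\mathcal O$ is the Teichmüller map. Write $d=Dm$ with $D=p^\tau$ and $p\nmid m$. Let $\delta=\gcd(m,q-1)$, and let $\sigma$ be the sum of the base-$p$ digits of $\delta$. Set
$$N=\tau e+\lfloor e/(p-1)\rfloor\quad\text{if }\tau\ge1,\qquad N=0\quad\text{if }\tau=0.$$
Throughout, $F$ has **no** nontrivial zero. The *class* of the variable $x_i$ is $v(a_i)\bmod d$. We rescale the variables so that coefficients in the same class have the same valuation.

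## 2. Precision and digits

### 2.1 Approximate zeros

Call $x\in K^s$ *$w$-critical* if some term $a_ix_i^d$ has valuation $w$ and $v(F(x))\ge w+N$.

**Lemma 2.1.** *Let $x$ be $w$-critical.*

*(i) We have $v(F(x))=w+N$.*

*If $p=2$ and $\tau\ge1$, so that $N=(\tau+1)e$, then in addition:*

*(ii) No term has valuation $w+\ell$ with $\ell$ even and $0<\ell<e$.*

*(iii) For all terms of valuation $w$, the residue of $a_ix_i^d/\pi^w$ is the same element $\beta\in k^*$. The residue of $F(x)/(2D\pi^w)$ lies outside the $\mathbb F_2$-hyperplane $\beta\{y+y^2:y\in k\}$.*

*Proof.* Every element of $1+\pi\mathcal O$ is an $m$-th power, and by Hensel's lemma every element of $1+\pi^{N+1}\mathcal O$ is a $d$-th power. If (i) failed, we could therefore replace a term $b$ of valuation $w$ by $b-F(x)$ and obtain a zero.

For $j=e-\ell/2$ we have
$$(1+\pi^jy)^D\equiv1+2^{\tau-1}\pi^{2j}y^2\pmod{\pi^{N-\ell+1}}.$$
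Multiplying a term of valuation $w+\ell$ by a suitable such factor cancels the leading digit of $F(x)$, contrary to (i). This proves (ii).

Likewise $(1+2y)^D\equiv1+2D(y+y^2)\pmod{\pi^{N+1}}$. A term with residue $\beta$ thus lets us change the residue of $F(x)/(2D\pi^w)$ by any element of the stated hyperplane. The set $\{y+y^2\}$ is the kernel of the trace, so distinct $\beta$ give distinct hyperplanes, and two of them span $k$. Now (iii) follows from (i). ∎

### 2.2 The degree of a digit

Let $X$ be a product of copies of $\mathbb F_p$. A locally constant function $g:X\to k$ is given by a unique polynomial of degree less than $p$ in each coordinate. Let $\deg g$ be its total degree, possibly with positive weights on the coordinates. We have $\deg gh\le\deg g+\deg h$ and $\deg g^p=\deg g$. Hence the indicator $\mathbf 1[g=0]=1-g^{q-1}$ has degree at most $f(p-1)\deg g$.

A function $\Phi:X\to K$ is *$(w,\sigma)$-admissible* if it is a series of terms $c[g]$, with $c\in K^*$ and $v(c)\to\infty$, such that
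$$\deg g\le\sigma p^{\lfloor(v(c)-w)/e\rfloor}.$$

**Lemma 2.2.** *Choose any elements $c_\ell\in K$ with $v(c_\ell)=\ell$, and expand an admissible function as $\Phi=\sum_\ell[y_\ell]c_\ell$. Then $\deg y_\ell\le\sigma p^{\lfloor(\ell-w)/e\rfloor}$.*

*Proof.* Let $\ell$ be the least valuation of a coefficient. A term with $v(c)=\ell$ can be written $c_\ell[\lambda g]+c'[g]$, with $\lambda\in k$ and $v(c')>\ell$. Witt vector addition gives
$$\sum_i[g_i]=\Big[\sum_ig_i\Big]+\sum_{n\ge1}p^n\big[S_n(g_1,g_2,\dots)^{p^{-n}}\big],$$
where $S_n$ is homogeneous of degree $p^n$. So $y_\ell$ satisfies the bound, and $\Phi-[y_\ell]c_\ell$ is admissible with all coefficients of valuation greater than $\ell$. We conclude by induction. ∎

## 3. Comparing consecutive precisions

### 3.1 A generic vector

Introduce digits $\zeta_{i,j}\in k$ for $j\in\mathbb Z$, and give $\zeta_{i,j}$ the *level* $v(a_i)+dj$. Let $X_w$ be the space of families $\zeta$ that vanish at all levels below $w$. A basis of $k$ over $\mathbb F_p$ gives it coordinates. Put
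$$b_i=a_i\Big(\sum_j[\zeta_{i,j}]\pi^{jm/\delta}\Big)^{\delta D},\qquad\Phi=\sum_ib_i .$$
Since $k^{*\delta}=k^{*m}$, we have $b_i=a_ix_i^d$ for some $x_i\in K$. Moreover $v(b_i)$ is the lowest level of a nonzero digit $\zeta_{i,j}$.

Write $\zeta=(z,\zeta')\in X_w$, where $\zeta'\in X_{w+1}$ and $z$ consists of the digits of level $w$. Their number is the number $n_w$ of variables of class $w$. For these variables, let $\bar b_i$ be the residue of $b_i/\pi^w$. It is a function of $z$ of degree at most $\sigma$.

**Lemma 3.1.** *On $X_w$ we have $\Phi=\pi^w\sum_i[\bar b_i]+\Psi$, where $\Psi$ is $(w+1,\sigma)$-admissible. In particular, $\Phi$ is $(w,\sigma)$-admissible.*

*Proof.* Expand $b_i$ by the multinomial theorem. Consider a term $c[\prod_j\zeta_{i,j}^{m_j}]$ whose multinomial coefficient is exactly divisible by $p^\nu$. By Legendre's formula, the base-$p$ digit sums of the $m_j$ add up to $\sigma+(p-1)\nu\le\sigma p^\nu$, and this bounds the degree of the product. Also $v(c)\ge w+1+e\nu$, except for the pure power of a digit of level $w$. That term differs from $\pi^w[\bar b_i]$ by $c'[\bar b_i]$ with $v(c')>w$. ∎

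### 3.2 Odd residue characteristic

**Theorem 3.2.** *If $p$ is odd or $\tau=0$, then $\Gamma^*(d,K)\le\sigma Dd+1\le d^2+1$.*

*Proof.* Write $\Phi=\sum[y_\ell]\pi^\ell$. Let $P_w$ be the indicator on $X_w$ of the condition $v(\Phi)\ge w+N$. It is nonzero, since $P_w(0)=1$. Lemma 2.1(i) gives
$$P_w(\zeta)\,\mathbf 1[y_{w+N}=0]=P_{w+1}(\zeta')\,\mathbf 1[z=0].\tag{1}$$
Here $\lfloor N/e\rfloor=\tau$, so $\deg y_{w+N}\le\sigma D$ by Lemmas 2.2 and 3.1. The two factors on the right of (1) involve disjoint sets of coordinates. Therefore
$$\deg P_{w+1}+f(p-1)n_w\le\deg P_w+f(p-1)\sigma D.$$
Shifting all digits by one place multiplies $\Phi$ by $\pi^d$, so $\deg P_{w+d}=\deg P_w$. Summing over $d$ consecutive values of $w$ gives $s\le\sigma Dd$. ∎

### 3.3 The last dyadic digit

From now on $p=2$ and $\tau\ge1$. The bound for $\deg y_{w+N}$ doubles, so we replace its indicator by a function of smaller degree. Say that $\zeta\in X_w$ has *colour* $\beta\in k^*$ if $z\ne0$ and all $\bar b_i$ lie in $\{0,\beta\}$.

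**Proposition 3.3.** *Expand $\Phi=\sum[y_\ell]c_\ell$ with any choice of the $c_\ell$. For each $\beta\in k^*$, let $\lambda_\beta:k\to\mathbb F_2$ be a nonzero linear form. There is a function $Q$ on $X_w$ such that:*

* *$Q=\mathbf 1[y_{w+N}=0]$ on $X_{w+1}$;*
* *$Q$ vanishes at every point of colour $\beta$ where $\lambda_\beta(y_{w+N})=1$;*
* *$\deg Q\le\sigma(fD+\max(D,f))$, and $Q$ has degree at most $\sigma fD$ in $\zeta'$;*
* *if $f=1$, a monomial of $Q$ involving $a$ coordinates of $z$ has degree at most $D+a/2$.*

*Proof.* Introduce $t\in\mathbb F_2^{n_w}$ with weights $1$, and give the coordinates of $\zeta$ weight $2/\sigma$. Then $\pi^w[\beta]\sum[t_i]+\Psi(\zeta)$ is $(w+1-e,1)$-admissible. Its digit of index $w+N$ has weighted degree at most $2D$. In ordinary degrees, this digit has the form
$$\sum_{|J|\le2D}g_{\beta,J}(\zeta)\prod_{i\in J}t_i,\qquad\deg g_{\beta,J}\le\sigma(D-|J|/2).$$
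The function $g=g_{\beta,\emptyset}$ does not depend on $\beta$, and it equals $y_{w+N}$ when $z=0$. At a point of colour $\beta$, we recover $y_{w+N}$ by setting $t_i=\bar b_i/\beta$.

Let $J\neq\emptyset$. Modulo $q-1$, each power of $2$ is a sum of two powers of $2$. Hence each $n\in[1,q-1]$ is congruent to a sum $\sum_{i\in J}m_{n,i}$ of positive integers whose binary digit sums total at most $\max(|J|,f)$. Put
$$\chi_{\beta,J}=\sum_{n=1}^{q-1}\prod_{i\in J}(\bar b_i/\beta)^{m_{n,i}}.$$
Its degree is at most $\sigma\max(|J|,f)$. At points that have a colour or have $z=0$, it is the indicator that $\bar b_i=\beta$ for all $i\in J$.

Complete $\lambda_\beta$ to a basis $\lambda_\beta,\lambda_{\beta,2},\dots,\lambda_{\beta,f}$ of the dual of $k$. Set $\Pi_\beta=\prod_{j\ge2}(1+\lambda_{\beta,j}(g))$ and
$$Q=\mathbf 1[g=0]+\sum_\beta\Pi_\beta\sum_{J\ne\emptyset}\chi_{\beta,J}\,\lambda_\beta(g_{\beta,J}).$$
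At a point of colour $\beta$ this equals $\Pi_\beta\cdot(1+\lambda_\beta(y_{w+N}))$. The remaining assertions follow term by term. ∎

**Theorem 3.4.** *If $p=2$ and $\tau\ge1$, then $\Gamma^*(d,K)\le\sigma Dd\,\big(1+\max(1/f,1/D)\big)+1$. This is at most $d^2+1$ when $m\ge3$.*

*Proof.* Choose the $\lambda_\beta$ according to Lemma 2.1(iii). Then (1) holds with $Q$ in place of $\mathbf 1[y_{w+N}=0]$, and we sum as before. If $\delta=1$, the result is $s\le2Dd$. Otherwise $\delta\ge3$, $f\ge2$ and $\sigma\le(\delta+1)/2\le2m/3$, so $s\le\frac32\sigma Dd\le d^2$. ∎

The case $d=2$ is classical [8, Ch. VI]. We also recall that the analogue of Theorem 1.1 for local fields of positive characteristic is due to Lang [9].

## 4. Powers of two

For the rest of the paper, $p=2$, $d=2^\tau\ge4$ and $s=d^2+1$. We seek a contradiction. Let $s_\gamma$ be the number of variables in the class $\gamma$, and call $\gamma$ *occupied* if $s_\gamma>0$. Put $e'=2\lceil e/2\rceil$.

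### 4.1 Reserved variables

A *block* is a set of variables together with values whose terms add up to some $c\ne0$. It behaves as a new variable with coefficient $c$, and its class is $v(c)\bmod d$. A *pair* is a block of two variables.

We set aside some disjoint blocks and use them to cancel digits. A *reserve of order $j$* in a class $\gamma$ consists of $j$ blocks of that class. Its delay is $H_\gamma=jd$ if $j\ge2$, and $H_\gamma=\max(d,e+1)$ if $j=1$. Put
$$\kappa_\gamma=2^{\lfloor(N-H_\gamma)/e\rfloor}\ \text{ if }H_\gamma\le N,\qquad\kappa_\gamma=0\ \text{ otherwise}.$$
For $j=1$ we have $\kappa_\gamma\le d/2$. The *gain* of the reserve is $d-\kappa_\gamma$ minus the number of variables it uses. Let $G$ be the total gain. For a class without a reserve, put $H_\gamma=0$ and $\kappa_\gamma=d$.

From now on, $X_w$, $\Phi$ and $n_w$ refer only to the variables that are not reserved. If the class of $\ell$ has a reserve, let $-c_\ell$ be the value of its block number $\lfloor\ell/d\rfloor\bmod j$, scaled to valuation $\ell$ by a power of $\pi^d$. Otherwise let $c_\ell=\pi^\ell$. Write $\Phi=\sum[y_\ell]c_\ell$ and define on $X_w$
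$$P_w=\prod_{\ell+H_\ell<w+N}\mathbf 1[y_\ell=0],\qquad R_w=\prod_{\substack{\ell+H_\ell=w+N\\H_\ell>0}}\mathbf 1[y_\ell=0].$$

**Lemma 4.1.** *If $P_w(\zeta)=1$ and $z\ne0$, then the reserved variables can be chosen so that the resulting vector $x$ is $w$-critical. If also $R_w(\zeta)=1$, then the class $w+N$ has no reserve, and we can arrange that $F(x)\equiv[y_{w+N}]c_{w+N}\pmod{\pi^{w+N+1}}$.*

*Proof.* Let $M=w+N-1$ for the first assertion and $M=w+N$ for the second. In a class $\gamma$ with a reserve, the nonzero digits $y_\ell$ with $\ell\le M$ satisfy $\ell>M-H_\gamma$.

If $H_\gamma=jd$, these digits correspond to distinct blocks. Each block can take the value $-[y_\ell]c_\ell$, because $[y_\ell]$ is a $d$-th power. If $H_\gamma=e+1$, we use the one block with the sum of the individual multipliers. The cross terms are divisible by $2$ and have valuation greater than $M$.

Thus we can cancel all digits of index at most $M$ in the classes with a reserve. The assertions follow, using Lemma 2.1(i) for the second. ∎

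Call a class $w$ *exposed* if $n_w>0$ and $w+N$ has no reserve. Take $Q_w=1$ if $w+N$ has a reserve. Otherwise take $Q_w$ from Proposition 3.3, with the forms $\lambda_\beta$ given by Lemma 2.1(iii). Then
$$P_wR_wQ_w=P_{w+1}\,\mathbf 1[z=0].\tag{2}$$
Put $B_w=\sum_{\ell+H_\ell=w+N}\kappa_\ell$. The function $R_wQ_w$ has degree at most $fB_w$ in $\zeta'$. If $w$ is not exposed, the same bound holds for its total degree.

### 4.2 Following a monomial

We call the $\mathbb F_2$-coordinates *bits* and view monomials as sets of bits. A monomial of a polynomial is *maximal* if no other monomial of that polynomial contains it. A maximal monomial survives when bits outside it are assigned arbitrary values.

Starting from any maximal monomial $T_0$ of $P_0$, we construct maximal monomials $T_w$ of $P_w$ for $w=-1,-2,\dots$. Let $S_w$ be the set of the $fn_w$ bits of level $w$. The set of lost bits and the *excess* of step $w$ are
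$$L_w=(T_{w+1}\cup S_w)\setminus T_w,\qquad\varepsilon_w=\max(0,|L_w|/f-B_w).$$
There are two ways to make a step.

**Direct steps.** The monomial $T_{w+1}\cup S_w$ occurs on the right of (2). It is therefore the union of a monomial of $P_w$ and one of $R_wQ_w$. Enlarge the former to a maximal monomial $T_w$. Then $\varepsilon_w=0$ unless $w$ is exposed. In all cases Proposition 3.3 gives
$$\varepsilon_w\le\rho_w:=\begin{cases}\min(d,\lfloor n_w/2\rfloor)&\text{if }f=1,\\ \max(1,d/f)&\text{if }f\ge2.\end{cases}\tag{3}$$
For $f=1$ it also gives
$$\varepsilon_w\le|L_w\cap S_w|/2.\tag{4}$$

**Shortcuts.** Assign values to some bits of $X_{w+1}$ outside $T_{w+1}$, and set to zero the level-$w$ digits of a set $I$ of at most two variables. Suppose that no point with $z\neq0$ and $P_w=1$ remains. On this slice, (2) holds with $Q_w(0,\zeta')$ in place of $Q_w$, and $T_{w+1}$ is still a monomial of $P_{w+1}$. Every monomial of the restriction of $P_w$ is contained in a monomial of $P_w$. The argument above therefore gives a step with $\varepsilon_w\le|I|$.

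At each stage we take an available step of least excess. For both kinds of step, $|L_w\setminus S_w|\le fB_w$, and so $f\varepsilon_w\le|L_w\cap S_w|$.

Let $u_w$ be the number of bits of $L_w\cap S_w$ that reappear in a later monomial. The *net excess* is $\varepsilon_w^*=\max(0,\varepsilon_w-u_w/f)$, and step $w$ is *costly* if $\varepsilon^*_w>0$. A costly step thus loses a bit of level $w$ forever. Define
$$E=\limsup_{n\to\infty}\frac1n\sum_{-nd\le w<0}\varepsilon_w^*.$$

**Proposition 4.2.** *For every choice of reserves, $E-G\ge1$.*

*Proof.* The function $P_w$ involves only bits of level at most $w+d(N+1)$. Hence $|T_w|$ is bounded, and a bit that reappears does so within a bounded number of steps. Counting the bits added and lost over $n$ periods, and letting $n\to\infty$, gives
$$\sum_\gamma n_\gamma\le\sum_\gamma\kappa_\gamma+E.$$
Adding the number of reserved variables to both sides gives $d^2+1\le d^2-G+E$. ∎

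It remains to choose reserves with $E-G<1$. We use two further lemmas.

**Lemma 4.3.** *Let $w<w'$ be costly steps with $w'-w$ even and less than $e$. Then $d\mid w'-w$ and $\varepsilon_w\le1$.*

*Proof.* Some bit of level $w'$, belonging to a variable $i$, lies outside $T_{w+1}$. Set it to $1$. Then $v(b_i)$ is one of $w',w'-d,\dots$ and is at least $w$. At a point with $z\ne0$ and $P_w=1$, Lemmas 4.1 and 2.1(ii) force $v(b_i)=w$. If $d\nmid w'-w$, this gives a shortcut with $I=\emptyset$, so $w$ is not costly. Otherwise it gives a shortcut with $I=\{i\}$. ∎

**Lemma 4.4.** *Let $f=1$. Suppose that more than $2^{t+1}$ elements have valuation $w$, and that their pairwise sums have at most $t$ distinct valuations below $w+e$. Then some pairwise sum has valuation exactly $w+e$.*

*Proof.* Below $w+e$, sums and differences have the same valuation. So $t$ digits determine each element modulo $\pi^{w+e}$, and three elements are congruent. Two of these three are congruent modulo $\pi^{w+e+1}$, and their sum has valuation $w+e$. ∎

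Thus, among more than $2^{t+1}$ blocks of valuation $w$, two can be merged into a block whose valuation lies in $(w,w+e]$ and avoids any $t$ prescribed values below $w+e$.

If $d\mid N$, reserve one variable in every occupied class. No class is then exposed, so $E=0\le G$. **We henceforth assume $d\nmid N$.**

### 4.3 Large ramification

Assume $e>d$. By Lemma 4.3 and (3):

* one class $w$ contributes at most $\max(1,\rho_w/\lceil e/d\rceil)$ to $E$;
* all classes of one parity together contribute at most $\max(1,d^2/e')$.

Reserve one variable in each occupied class. Each reserve gains $d/2-1$. This covers the contribution of its class if $f\ge2$, since that contribution is at most $\max(1,d/4)$. It also does so if $d\ge8$ and $e>2d$, since the contribution is then at most $d/3$.

If $f=1$, $d\ge16$ and $d<e<2d$, reserve four single variables instead in each class with $s_\gamma\ge5$. Such a class gains at least $d-d/4-4\ge d/2$ and contributes at most $d/2$. The other occupied classes contribute at most $1$ each. Again $E\le G$.

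This leaves $f=1$ with either $d=4$, or $d=8$ and $e\in\{9,11,13,15\}$. These cases are treated in A.1.

### 4.4 Small ramification

Assume $e<d$, and put $r=\lfloor N/d\rfloor+1\le\tau+1$. In each occupied class, reserve $\min(r,s_\gamma)$ single variables. As the order runs from $1$ to $r$, the number $\kappa_\gamma$ decreases strictly from some $\kappa\le d/2$ to $0$. So every occupied class gains at least $d-1-\kappa$.

Let $U=\{\gamma:s_\gamma>r\}$ and $h=|U|$. Each class of $U$ gains $d-r$, and only these classes can be exposed.

If $f\ge2$, then $\rho_\gamma\le d/2\le d-r$ unless $(d,e)=(4,3)$, which is treated in A.2. Now let $f=1$. The cases $(d,e)=(4,2),(4,3),(8,5),(8,7)$ are treated in A.3, and we exclude them here. By Lemma 4.3, costly steps of the same parity are at least $e'$ apart.

**First case.** Suppose that some class of $U$ is not exposed, or that two distinct elements of $U+d\mathbb Z$ of the same parity are less than $e'$ apart. Let $\nu$ be the upper mean number of costly steps per period. Then $\nu\le h-1$ and $\nu\le2d/e'$. Also $\nu\le d-h$, since $w+N\notin U$ for exposed $w$. It follows that $\nu\le d/2-1$ and
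$$E-G\le d\nu-(d-r)h\le r(\nu+1)-d.$$

If $r\le2$, this is at most $0$. If $r\ge3$, then $d\ge16$ and $2d/e\le\tau+1$. Hence $r(2d/e+1)\le4(\tau+1)$, which is at most $d$ for $d\ge32$. For $d=16$, the possible values of $(r,e')$ are $(3,8)$, $(3,10)$, $(4,10)$, $(4,12)$, $(5,14)$ and $(5,16)$. All of them satisfy $r(32/e'+1)<17$. Thus $E-G<1$.

**Second case.** Now every class of $U$ is exposed, and elements of $U+d\mathbb Z$ of the same parity are at least $e'$ apart. Counting only the gains of $U$, we have
$$E-G\le rh,\qquad h\le\min(d/2,\,2\lfloor d/e'\rfloor).\tag{5}$$

We claim that the bound $rh$ can be lowered by $\theta=d-2-\kappa$. Call $w\in U$ an *end* if $w+e\notin U$. An end $w$ exists, because $U+N\ne U$. If $n_w\le4$, then $\rho_w\le2$ and the claim holds. Otherwise, as $(w,w+e)$ contains at most one element of $U+d\mathbb Z$, Lemma 4.4 gives a pair whose class lies outside $U$. If that class is occupied, its gain of at least $\theta$ has not been counted yet. If it is unoccupied, we reserve the pair, which gains $\theta$. This proves the claim.

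If $r=1$, then $\theta=d-2\ge rh$. If $r\ge2$ and $d\ge32$, put $u=d/e\le\tau+1$. Then $rh\le2(\tau+1)+2\lfloor u\rfloor$. For $u\le2$ this is at most $d/2-2\le\theta$; the one exception, $(d,e)=(32,16)$, has $d\mid N$. For $u>2$ we have $\kappa\le d/4$, and the bound is at most $3d/4-2\le\theta$. Here we use that $\lfloor u\rfloor\le5$ when $d=32$.

For $(d,e)=(8,3),(16,4),(16,8)$ we have $N\equiv e'\pmod d$, so the spacing in $U$ is at least $e'+2$. This observation and (5) give the following table of the remaining cases.

| $d$ | $e$ | $rh$ at most | $\theta$ at least |
|---|---|---|---|
| 8 | 3 | 4 | 4 |
| 16 | 4, 5, 6 | 8 | 10 |
| 16 | 8, 9 | 6 | 6 |
| 16 | 7 | 12 | 10 |
| 16 | 10, …, 15 | 10 | 6 |

In the last two rows we need to save $4$ more. A class of $U$ with $n_\gamma\le4$ saves $14$ by itself. A class with $5\le n_\gamma\le25$ has $\rho_\gamma\le12$, so it saves $4$ in addition to the pair. Assume therefore that all $n_\gamma\ge26$ on $U$. It suffices to find a second block, of at most four variables, in another class outside $U$, since $16-8-4=4$.

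Let $\gamma$ be the class of the first pair. If some end $w'$ has $w'+e\not\equiv\gamma$, Lemma 4.4 with $t=2$ gives a second pair.

If no choice of the first pair allows this, then $w$ is the only end and every such choice has valuation $w+e$. We extract ten disjoint pairs of this valuation. We have $w+2e\notin U$. Otherwise repeated addition of $e$ would lead within $U$ from $w+2e$ to the only end $w$, and $e$ would have order at most $h+1$ modulo $16$. This is false in both rows. Now apply Lemma 4.4 with $t=2$ to nine of the pairs, avoiding $U$. It gives the required block of four variables.

Together with the appendix, this contradicts Proposition 4.2 in every case and proves Theorem 1.1. ∎

## Appendix A. Degrees four and eight

In A.1 and A.2 we reserve one variable in each occupied class, and $h$ denotes the number of occupied classes. When a further block is used, we choose it first.

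### A.1 The cases $f=1$ and $e>d$

We have $(1+\pi)^d\equiv1+\pi^d\pmod{\pi^{d+1}}$. We may therefore assume that the $\pi^d$-digit of each unit $a_i/\pi^{v(a_i)}$ vanishes. Then no sum of two coefficients of valuation $w$ has valuation $w+d$. We use the two bounds of Section 4.3.

**Degree $8$, with $e\in\{9,11,13,15\}$.** A parity with one, two, or at least three occupied classes contributes to $E-G$ at most $1$, $64/e'-6$, or $64/e'-9$ respectively. So $E-G\le2$, and we may assume that $h\le2$, or that $h=3$ and $e=9$.

Choose an occupied $w$ with $w+e$ unoccupied. If $s_w\le8$, this class contributes at most $3/2-3$, and $E-G\le1/2$. If $s_w\ge9$, note that the other occupied classes meet $(w,w+e)$ at most twice. Lemma 4.4 gives a pair in an unoccupied class, and reserving it gains $2$.

**Degree $4$, with $e\equiv2\pmod4$.** Here $N\equiv2\pmod 4$, so each parity has at most one exposed class. If $e\ge10$, each such class contributes at most $1/3$ to $E-G$.

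Let $e=6$. An exposed class contributes at most $1$ to $E-G$, and at most $1/2$ if it has at most eight variables. If two classes are exposed, they contain all $17$ variables. We may thus assume that class $0$ is exposed and that $s_0\ge9$.

* If both odd classes are occupied, then $E\le2<G$.
* If exactly one odd class is occupied, Lemma 4.4 with $t=2$ gives a pair in an unoccupied class. Reserving it gains $0$ and leaves at most one exposed class. So $E\le2=G$.
* If no odd class is occupied, then $s_0=17$. Lemma 4.4 with $t=3$ gives a pair in class $2$, and reserving it makes $E=0$.

**Degree $4$, with $e$ odd.** Since $N\equiv\pm1\pmod4$, all exposed classes have the same parity. Hence $E\le8/3$, which suffices if $h\ge2$. If $h=1$ and $e>8$, then $E\le4/3$, which also suffices.

Let $h=1$ and $e\in\{5,7\}$, and take all the $a_i$ to be units. If some $a_i+a_j$ has class $N$, reserving this pair makes $E=0$. Otherwise any five coefficients include two that are congruent modulo $\pi^{9-e}$.

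We claim that a shortcut exists at step $w$ whenever five bits of level $w+8$ lie outside $T_{w+1}$. Choose two of them, belonging to variables $i,j$ with $a_i\equiv a_j\pmod{\pi^{9-e}}$. Set the first to $1$ and the second to $0$, and take $I=\{i,j\}$. Scale so that $w=0$. By Lemma 2.1(ii), a critical vector arising from this slice has no term of valuation $4$. So $v(x_i)=2$ and $v(x_j)\ge3$. Adding $\pi^{e-2}$ to both $x_i$ and $x_j$ changes $F$ by
$$(a_i+a_j)\pi^{4e-8}+6a_ix_i^2\pi^{2e-4}\pmod{\pi^{3e+1}}.$$
This has valuation $3e=N$, so it cancels the leading digit of $F$. That contradicts Lemma 2.1(i) and proves the claim.

A step with $\varepsilon^*>2$ is direct, and by (4) it loses at least five bits of its own level forever. By the claim and Lemma 4.3, such steps are at least three periods apart. Moreover, the step one period before any step with $\varepsilon^*>1$ is not costly. Since $\varepsilon^*\le4$, we get $E\le1+2/3<G+1$.

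### A.2 The case $f\ge2$, $d=4$, $e=3$

Again all exposed classes have the same parity, so costly steps are at least $4$ apart. Thus $E\le\max(1,4/f)$, while $G=h$. Only $f=2$, $h=1$ remains, and we may assume that all $a_i\equiv1\pmod\pi$. It suffices to find a block of class $1$ with at most three variables, since reserving it gives $E=0\le G$.

If two coefficients differ modulo $\pi^2$, their sum is such a block. Otherwise, after dividing by $a_1$, write
$$a_i\equiv1+[\alpha_i]\pi^2+[\gamma_i]\pi^3\pmod{\pi^4}.$$
Five of the $17$ variables have the same $\alpha_i$. Among them, three have $\gamma_i$ all equal or all distinct. Let $\omega$ generate $\mathbb F_4^*$. In a suitable order, $\gamma_1+\omega\gamma_2+\omega^2\gamma_3=0$. So the values $x_i=[\omega]^{i-1}$ give a sum in $\pi^4\mathcal O$.

Multiplying $x_1$ by $1+[y]\pi$ and $x_2$ by $1+[y']\pi$ adds
$$\pi^4[y+\omega y']+6\pi^2[(y+\omega^2y')^2]\pmod{\pi^6}.$$
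The two linear forms are independent, so we can make the sum have valuation exactly $5$.

### A.3 The cases $f=1$ and $(d,e)=(4,2),(4,3),(8,5),(8,7)$

Keep the reserves of Section 4.4. The gain $d-r$ of a class of $U$ is $2$, $1$, $5$ and $4$ respectively. We show that no direct step has larger excess.

We change the parametrization by setting $b_i=a_i\pi^{dj}$, where $j$ is the least index with $\zeta_{i,j}=1$. Explicitly,
$$b_i=\sum_ja_i\pi^{dj}\Big[\zeta_{i,j}\prod_{j'<j}(1+\zeta_{i,j'})\Big].$$
On $X_w$, the term numbered $n\ge0$ has degree $n+1\le2^n$ and valuation at least $w+nd$. Since $d\ge e+1$, Lemma 3.1 still holds. So do Proposition 3.3 and Sections 4.1 and 4.2.

After a direct step at $w$, let $A$ be the set of variables whose bit of level $w$ is lost. By (4), $\varepsilon_w\le\lfloor|A|/2\rfloor$. If the level-$w$ bit of a variable $i\in A$ is set to $1$, then $P_w$ no longer depends on the other bits of $i$, yet it keeps the monomial $T_w$. Hence $T_w$ contains no bit of $i$. We can therefore prescribe all the digits of the variables in $A$ and still solve $P_w=1$.

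Scale so that $w=0$ and the $a_i$ with $i\in A$ are units. A *move* $y\to y'$ is the element $y'^d-y^d$, where $y\in\{0,1,\pi,\pi^2,\dots\}$ and $y'\in\mathcal O$. Lemmas 4.1 and 2.1(i) give:

$(*)$ *If the $\mu_i$ are moves, at least one of them from a unit to a unit, then $v\big(\sum_{i\in A}a_i\mu_i\big)\ne N$.*

Unused variables make the move $1\to1$. When $e$ is odd, we choose $\pi$ with $\pi^e=2$.

**The case $(4,2)$.** Any three units include two that are congruent modulo $\pi^2$, say $a_1$ and $a_2$. One of $a_1\pm a_2$ has valuation $2$. The moves $\pm\pi^4$ then contradict $(*)$. So $|A|\le2$.

**The case $(4,3)$.** Modulo $\pi^{10}$, the moves $0\to\pi^2$ and $\pi\to\pi+\pi^2$ are $\pi^8$ and $\pi^8+\pi^9$. One of $(a_1+a_2)\pi^8$ and $(a_1+a_2)\pi^8+a_2\pi^9$ has valuation $9$. So $|A|\le2$.

**The case $(8,7)$.** Suppose $|A|\ge4$. Modulo $\pi^{29}$, the moves $0\to\pi^3$, $\pi^2\to\pi^2+\pi^3$ and $\pi\to\pi+\pi^4$ are
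$$\pi^{24},\qquad\pi^{24}+\pi^{27},\qquad\pi^{27}+\pi^{28}.$$
The move $1\to1+\pi^6$ has valuation $26$. By $(*)$, no $a_i+a_j$ has valuation $1$, $2$ or $4$. We may thus assume $a_1\equiv a_2\pmod{\pi^5}$ and $a_2\equiv a_3\pmod{\pi^2}$. The three displayed moves, weighted by $a_1,a_2,a_3$, have a sum of valuation $28$, contrary to $(*)$. So $|A|\le3$.

**The case $(8,5)$.** Suppose $|A|\ge12$. Modulo $\pi^{21}$, the moves $0\to\pi^2$, $\pi\to\pi+\pi^2$, $1\to1+\pi^3$ and $1\to1+\pi^4$ are
$$\pi^{16},\qquad\pi^{16}+\pi^{17}+\pi^{20},\qquad\pi^{16}+\pi^{17}+\pi^{18},\qquad\pi^{18}+\pi^{19}.$$
The sum of the last two is the move $1\to(1+\pi^3)(1+\pi^4)$. The four moves span an $\mathbb F_2$-hyperplane $W$ of $\pi^{16}\mathcal O/\pi^{21}\mathcal O$. It has elements of each valuation $16,\dots,19$, and it contains neither $\pi^{20}$ nor $\pi^{16}+\pi^{18}$.

By $(*)$, no $a_i+a_j$ has valuation $2$ or $4$. The coefficients therefore have at most four residues modulo $\pi^5$, and after scaling three of them are congruent to $1$. These three variables produce every element of $W$, with one of them staying a unit. By $(*)$, any weighted sum of moves of the other nine variables that lies in $\pi^{16}\mathcal O$ must belong to $W$.

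In particular $a_iW\subset W$ for these nine. This forces $a_i\equiv1\pmod{\pi^5}$, since otherwise $(a_i-1)W$ would contain $\pi^{20}$.

The element $(1+\pi^2)^8-1$ has valuation $13$. So the moves $1\to(1+\pi^2)^{\pm1}$ show that no $a_i-a_j$ has valuation $7$. The nine coefficients thus have at most four residues modulo $\pi^8$, and three of them, say $a_1,a_2,a_3$, are congruent.

Put $u=(1+\pi)^8$. For distinct $i,j\le3$, the element
$$a_i(u-1)+a_j(u^{-1}-1)=(u-1)(a_i-a_j/u)$$
lies in $\pi^{16}\mathcal O$, hence in $W$. Summing over $(i,j)=(1,2),(2,3),(3,1)$ shows that $W$ contains
$$(a_1+a_2+a_3)(u-1)^2/u\equiv\pi^{16}+\pi^{18}\pmod{\pi^{21}},$$
a contradiction. So $|A|\le11$.

In all four cases $\varepsilon_w\le d-r$, and therefore $E\le G$. ∎
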